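\documentclass[reqno, 12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title[Hemisphere Rigidity]{Hemisphere rigidity without the Codazzi condition}
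\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact connected Riemannian manifold of dimension
$n\geq4$ with $\sec\geq1$, whose boundary is isometric to the unit
sphere, is isometric to the standard hemisphere. Nothing is assumed
about the second fundamental form. This removes the Codazzi hypothesis
from a recent theorem of Ge, Lai, and Zhu. Their three-dimensional
examples show that the range $n\geq4$ is optimal.

The curvature bound makes the second fundamental form a saddle tensor
whose Codazzi defect is controlled by its two-by-two minors. We show
that such a tensor on $\Sph^m$ vanishes when $m\geq3$. For $m\geq4$ a
classical nullity argument suffices. On $\Sph^3$ we are led to a
Cauchy--Riemann system on a space of great circles, whose ellipticity
may degenerate. We control it by an estimate with Monge--Amp\`ere
weights that is independent of the ellipticity.
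\end{abstract}
\maketitle

\section{Introduction}

A basic question about a compact manifold with boundary is how much of
its geometry is determined by a lower curvature bound and the metric of
the boundary. For the hemisphere, the standard answer is due to Hang
and Wang \cite[Theorem~2]{HW}. Let $\nu$ be the outward unit normal of
a compact connected manifold $(M^n,g)$, and let
$h(X,Y)=g(\nabla^M_X\nu,Y)$. They proved that
\begin{equation*}
	\Ric_g\geq(n-1)g,\qquad \partial M\cong\Sph^{n-1},\qquad h\geq0
\end{equation*}
together imply that $M$ is isometric to the hemisphere $\Sph^n_+$.
Here and below, $\Sph^m$ has radius one. The extensions in
\cite{MW,L} also impose inequalities on $h$ or on its trace. Convexity
of the boundary is likewise built into the rigidity theorems of Grove
and Petersen \cite{GP} for Alexandrov spaces.

Ge, Lai, and Zhu \cite[Theorem~A]{GLZ} recently showed that, if
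$\sec_g\geq1$ and $n\geq4$, convexity can be exchanged for the
assumption that $h$ is a Codazzi tensor. This assumption says that
$R^M(X,Y)\nu=0$ for all $X,Y$ tangent to the boundary. We prove that
it can be dropped.

\begin{theoremx}\label{thm:main}
	Let $(M^n,g)$, $n\geq4$, be a compact connected Riemannian manifold
	with smooth boundary. Assume that
	\begin{enumerate}
		\item $\sec_g\geq1$;
		\item $\partial M$, with its induced metric, is isometric to
		$\Sph^{n-1}$.
	\end{enumerate}
	Then $(M,g)$ is isometric to $\Sph^n_+$.
\end{theoremx}

\begin{remark}
	The range of dimensions is optimal. A counterexample with $n=3$ is
	constructed in \cite[Theorem~B]{GLZ}. For $n=2$, take a domain in
	$\Sph^2$ bounded by a nongeodesic curve of length $2\pi$.
\end{remark}

\begin{remark}\label{rem:ricci}
	In place of~(1), it is enough to assume that $\Ric_g\geq(n-1)g$
	on $M$ and that $\sec_g(\Pi)\geq1$ for all planes
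	$\Pi\subset T_pM$ with $p\in\partial M$.
\end{remark}

Theorem~\ref{thm:main} follows from a statement about hypersurfaces,
in which the ambient manifold need not be complete.

\begin{theoremx}\label{thm:hypersurface}
	Let $N$ be a closed manifold of dimension $n-1\geq3$ and constant
	curvature one, isometrically immersed in $(M^n,g)$. If
	$\sec_g\geq1$ at all points of the image, then $N$ is totally
	geodesic.
\end{theoremx}

This is related to the theory of submanifolds with nullity. Building
on the nullity foliations studied by Ferus \cite{F1,F2}, Borisenko
\cite{B} proved that a compact submanifold with $\sec\leq1$ in a
manifold with $\sec\geq1$ is totally geodesic if its codimension is
small enough relative to its dimension. Our argument for $n\geq5$ is of
this classical kind and uses only $\sec_N\leq1$. We claim no novelty
for that step, and include it because its formulas are needed later.

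The main new case is $n=4$, which no such theorem can cover. Indeed,
Cartan's minimal isoparametric hypersurface in $\Sph^4$ \cite{C} has
principal curvatures $\sqrt3,0,-\sqrt3$. It therefore has
$\sec\leq1$, and it is not totally geodesic.

We reduce Theorem~\ref{thm:hypersurface} to a problem on the round
sphere. For a symmetric two-tensor $h$, put
\begin{align*}
	\delta(X,Y)&=h(X,Y)^2-h(X,X)h(Y,Y),\\
	C(X,Y,W)&=(\nabla_Xh)(Y,W)-(\nabla_Yh)(X,W).
\end{align*}
As in \cite{GLZ}, $h$ is \emph{saddle} if $\delta\geq0$. We call a
saddle tensor \emph{almost Codazzi} if there is a constant $K\geq0$
such that
\begin{equation}\label{eq:almost}
	C(X,Y,Y)^2\leq K\,|Y|^2\,\delta(X,Y)\qquad\text{for all }X,Y.
\end{equation}
The constant is not required to be small. In
Theorem~\ref{thm:hypersurface}, the second fundamental form satisfies
\eqref{eq:almost} automatically.

\begin{theoremx}\label{thm:tensor}
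	For $m\geq3$, every smooth almost Codazzi saddle tensor on
	$\Sph^m$ is zero.
\end{theoremx}

The case $K=0$ is the vanishing theorem of \cite[Section~2]{GLZ}. Its
proof starts by writing $h$ in terms of a potential function, which is
not available when $K>0$.

We outline the argument on $\Sph^3$. If $h\neq0$, the set where $h$
has rank two is fibered by great circles. The part of $h$ that is odd
under the antipodal map descends to a vector-valued one-form $\theta$
on a surface $\Sigma$ parametrizing these circles. We look for two
multipliers that turn $\theta$ into closed one-forms with nowhere
vanishing wedge product. Stokes' theorem will then give a
contradiction, as in the signed area argument of \cite{GLZ}.

The multipliers must solve a Cauchy--Riemann equation on $\Sigma$. The
difficulty is that $\Sigma$ is in general an open surface, with no
regularity at its boundary and no uniform ellipticity. Following Gluck
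and Warner \cite{GW}, we describe $\Sigma$ as the graph of a
contraction. Kirszbraun's theorem then allows us to approximate it by
closed surfaces, on which the Riemann--Roch theorem provides solutions.
The key to passing to the limit is Proposition~\ref{prop:estimate}. It
is a weighted estimate in the spirit of H\"ormander \cite{H}, with a
constant independent of the contraction.

Section~\ref{sec:nullity} derives \eqref{eq:almost} and studies the
nullity foliation. Section~\ref{sec:circles} constructs $\Sigma$ and
$\theta$, and Section~\ref{sec:estimate} proves the uniform estimate.
Section~\ref{sec:vanishing} completes the proofs of the three theorems.

\section{Almost Codazzi saddle tensors and their nullity}\label{sec:nullity}

Let $h$ be a smooth symmetric two-tensor on a Riemannian manifold
$N^m$, and let $A$ be the associated endomorphism. We write
$\sigma_r(A)$ for the $r$th elementary symmetric function of its
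eigenvalues. If $h$ is saddle, then evaluating $\delta$ on pairs of
eigenvectors shows that $A$ has at most one eigenvalue of each sign.
Hence $\rank A\leq2$, and the smooth function
\begin{equation*}
	\rho=-\sigma_2(A)\geq0
\end{equation*}
is positive exactly where the rank is two. Moreover,
$\delta(X,Y)\leq\rho|X|^2|Y|^2$.

The tensor $C$ is skew in its first two arguments and has zero cyclic
sum. Therefore
\begin{align*}
	3C(X,Y,W)={}&\bigl(C(X,Y,W)+C(X,W,Y)\bigr)\\
	&-\bigl(C(Y,X,W)+C(Y,W,X)\bigr).
\end{align*}
Each bracket is a polarization of the expression in \eqref{eq:almost}.
Thus an almost Codazzi saddle tensor satisfies
\begin{equation}\label{eq:full-defect}
	C(X,Y,W)^2\leq K_1\,\rho\,|X|^2|Y|^2|W|^2
\end{equation}
for some constant $K_1$.

\begin{lemma}\label{lem:gauss-codazzi}
	Let $N$ be a closed immersed hypersurface of $(M,g)$ with unit
	normal $\nu$. The case $N=\partial M$ is allowed. Suppose that
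	$\sec_N\leq1$ and that $\sec_g\geq1$ at the points of $N$. Then the
	second fundamental form is an almost Codazzi saddle tensor, and
	$\sec_N=1$ on every plane containing a nonzero vector of $\ker A$.
\end{lemma}

\begin{proof}
	For $Y\in T_pN$, the symmetric bilinear form
	\begin{equation*}
		\mathcal R_Y(X,X')=\langle R^M(X,Y)Y,X'\rangle
		-|Y|^2\langle X,X'\rangle+\langle X,Y\rangle\langle X',Y\rangle
	\end{equation*}
	is positive semidefinite on $T_pM$. For $X\in T_pN$, the equations
	of Gauss and Codazzi give
	\begin{align*}
		\mathcal R_Y(X,X)
		&=\delta(X,Y)+\bigl(\sec_N(X,Y)-1\bigr)|X\wedge Y|^2,\\
		\mathcal R_Y(X,\nu)&=-C(X,Y,Y).
	\end{align*}
	The first identity shows that
	$0\leq\mathcal R_Y(X,X)\leq\delta(X,Y)$. It also gives the last
	assertion, since $\delta(X,Y)=0$ for $X\in\ker A$. By the
	Cauchy--Schwarz inequality,
	\begin{equation*}
		C(X,Y,Y)^2\leq\mathcal R_Y(\nu,\nu)\,\delta(X,Y).
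	\end{equation*}
	Finally, $\mathcal R_Y(\nu,\nu)\leq K|Y|^2$ by compactness.
\end{proof}

The next proof is the argument of \cite{F1,F2}, with
\eqref{eq:almost} in place of the Codazzi equation.

\begin{proposition}\label{prop:nullity}
	Let $N^m$, $m\geq3$, be complete, and let $h\not\equiv0$ be an
	almost Codazzi saddle tensor. Suppose that every plane containing a
	nonzero vector of $\ker A$ has curvature one. Then $m=3$, and
	$\Omega=\{\rho>0\}$ is nonempty. A geodesic tangent to $\ker A$ at
	one point of $\Omega$ stays in $\Omega$ and is tangent to $\ker A$
	for all time.
\end{proposition}

\begin{proof}
	Let $r\in\{1,2\}$ be the maximal rank of $A$. On the open set
	$\Omega_r$ where it is attained, $\mathcal N=\ker A$ is a smooth
	distribution of dimension $m-r\geq1$. By \eqref{eq:almost}, the
	bilinear form $C(Z,\cdot,\cdot)$ is skew for $Z\in\mathcal N$. For
	local sections $Z,Z'$ of $\mathcal N$, this gives
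	\begin{equation*}
		0=C(Z,Y,Z')+C(Z,Z',Y)=-2h(\nabla_ZZ',Y)+h(\nabla_{Z'}Z,Y).
	\end{equation*}
	Interchanging $Z$ and $Z'$ and comparing, we find
	$\nabla_ZZ'\in\mathcal N$. So $\mathcal N$ is integrable, with
	totally geodesic leaves.

	Define $B_Z:\mathcal N^\perp\to\mathcal N^\perp$ by
	$B_ZY=(\nabla_YZ)^\perp$. It is tensorial in $Z\in\mathcal N$. Let
	$\gamma$ be a unit-speed geodesic with $\gamma(0)\in\Omega_r$ and
	$\dot\gamma(0)\in\mathcal N$. Let $I$ be the maximal interval about
	$0$ on which $\gamma$ lies in $\Omega_r$. On $I$, put
	$Z=\dot\gamma$ and $B=B_Z$, and trivialize $\mathcal N^\perp$ by
	parallel transport.

	The curvature hypothesis gives $R^N(Y,Z)Z=Y$ for $Y\perp Z$. Hence
	$B$ satisfies the Riccati equation $B'+B^2+1=0$. The solution of
	$S'=BS$, $S(0)=1$, is invertible on $I$ and satisfies $S''=-S$.
	Therefore
	\begin{equation}\label{eq:jacobi}
		S(t)=\cos t+\sin t\,B(0),\qquad B=S'S^{-1}.
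	\end{equation}
	For $Y,W\in\mathcal N^\perp$ we have
	\begin{equation}\label{eq:defect-along}
		C(Z,Y,W)=h'(Y,W)+h(BY,W).
	\end{equation}
	The left side is skew in $Y,W$, so
	\begin{equation}\label{eq:evolution}
		h'(Y,W)=-\tfrac12\bigl(h(BY,W)+h(Y,BW)\bigr).
	\end{equation}
	It follows that $\sigma_r(A)'=-(\operatorname{tr}B)\sigma_r(A)$,
	and hence
	\begin{equation}\label{eq:conserved}
		\sigma_r(A)\det S\quad\text{is constant on }I.
	\end{equation}
	Since $\det S$ is bounded, $\sigma_r(A)$ cannot tend to zero at an
	endpoint of $I$. Thus $I=\R$, and $S(t)$ is invertible for all $t$.

	By \eqref{eq:jacobi}, $B_Z$ has no real eigenvalue for any nonzero
	$Z\in\mathcal N$. This excludes $r=1$. Let $Y_1,Y_2$ be an
	orthonormal basis of $\mathcal N^\perp$. The linear function
	$Z\mapsto\langle B_ZY_1,Y_2\rangle$ is then injective on
	$\mathcal N$, so $m-2=1$.
\end{proof}

This proves Theorem~\ref{thm:tensor} for $m\geq4$.

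\section{Descent to a surface of great circles}\label{sec:circles}

Let $h\not\equiv0$ be an almost Codazzi saddle tensor on
$\Sph^3\subset\R^4$. By Proposition~\ref{prop:nullity},
$\Omega=\{\rho>0\}$ is a nonempty union of disjoint great circles
tangent to $\ker A$. We write $Z$ for a local unit section of $\ker A$.

\subsection{The odd part of the tensor}

Let $\iota$ be the antipodal map, and set
$h^-=\frac12(h-\iota^*h)$. The objects attached to $h^-$ are denoted by
$A^-$, $C^-$, and $\rho^-=-\sigma_2(A^-)$. Passing to $h^-$ makes the
Codazzi equation exact in the direction of the circles.

\begin{lemma}\label{lem:odd}
	On $\Omega$ we have
	\begin{equation*}
		A^-Z=0,\qquad C^-(Z,\cdot,\cdot)=0,\qquad
		\rho\leq\rho^-\leq(1+K_1)\rho.
	\end{equation*}
	Moreover, \eqref{eq:full-defect} holds on $\Omega$ with $C^-$ in
	place of $C$.
\end{lemma}

\begin{proof}
	Fix one of the circles, spanning a plane $P\subset\R^4$. Along it,
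	$\mathcal N^\perp$ is the constant plane $P^\perp$, and parallel
	transport is the identity. Since $B(0)$ has no real eigenvalue, it
	generates an algebra $\R\oplus\R J$ with $J^2=-1$. By
	\eqref{eq:jacobi}, $S(t)$ and $B(t)=\alpha(t)+\beta(t)J$ lie in this
	algebra. Choose the sign of $J$ so that $\beta(0)>0$. Then $\beta$
	is the derivative of the argument of $S$, which increases by $\pi$
	on $[0,\pi]$. In particular, $\beta=1$ somewhere on the circle.

	On $P^\perp$, split $h=h_1+h_2$, where
	\begin{equation*}
		h_1(J\cdot,J\cdot)=h_1,\qquad h_2(J\cdot,J\cdot)=-h_2.
	\end{equation*}
	The form $h_1(J\cdot,\cdot)$ is skew, and $h_2(J\cdot,\cdot)$ is
	symmetric. Equation \eqref{eq:evolution} therefore splits into
	$h_1'=-\alpha h_1$ and $h_2'=-h_2(B\cdot,\cdot)$. Its solution is
	\begin{equation*}
		h_1(t)=(\det S(t))^{-1/2}h_1(0),\qquad
		h_2(t)=h_2(0)\bigl(S(t)^{-1}\cdot,\cdot\bigr).
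	\end{equation*}
	Since $S(t+\pi)=-S(t)$, the part $h_1$ is even under $\iota$ and
	$h_2$ is odd. Thus $A^-Z=0$ and $h^-=h_2$ on $P^\perp$.

	Formula \eqref{eq:defect-along} applies to $h^-$ as well, and gives
	$C^-(Z,Y,W)=0$ for $Y,W\in P^\perp$. Also
	$C^-(Z,Y,Z)=-h^-(Y,\nabla_ZZ)=0$. Hence $C^-(Z,\cdot,\cdot)=0$.

	In a basis in which $J$ is the standard rotation, $h_1$ is scalar
	and $h_2$ is trace-free. Consequently,
	\begin{equation*}
		\rho^-=\rho+\det h_1,\qquad\det h_1\geq0.
	\end{equation*}
	By \eqref{eq:defect-along}, $C(Z,Y,W)=\beta\,h_1(JY,W)$. So
	\eqref{eq:full-defect} gives $\beta^2\det h_1\leq K_1\rho$. The
	ratio $\det h_1/\rho$ is constant along the circle by
	\eqref{eq:conserved}. Evaluating it where $\beta=1$, we obtain
	$\det h_1\leq K_1\rho$.

	Finally, \eqref{eq:conserved} gives $\rho\circ\iota=\rho$ on
	$\Omega$. The last assertion follows from
	$C^-=\frac12(C-\iota^*C)$.
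\end{proof}

Fix a connected component $\Omega_0$ of $\Omega$, and define
\begin{equation*}
	\mathcal P:\Omega_0\longrightarrow\Gr_2(\R^4),\qquad
	\mathcal P(x)=\R x\oplus\ker A(x).
\end{equation*}
For a plane $P$, put $V_P=\R^4/P$. Then $T_P\Gr_2(\R^4)=\Hom(P,V_P)$.
We identify $V_P$ with $P^\perp$ when measuring lengths.

For $Y\in P^\perp$, where $P=\mathcal P(x)$, the homomorphism
$d\mathcal P_x(Y)$ sends $x$ to $Y$. Hence $\mathcal P$ has rank two,
and its fibers are exactly our circles. Its image $\Sigma$ is a
connected surface, and $\mathcal P:\Omega_0\to\Sigma$ is a circle
bundle. Distinct planes of $\Sigma$ meet only at the origin. For every
nonzero $x\in P\in\Sigma$, the evaluation map
\begin{equation}\label{eq:evaluation}
	e_x:T_P\Sigma\longrightarrow V_P,\qquad T\longmapsto Tx,
\end{equation}
is an isomorphism. As in \cite{McK}, a surface in $\Gr_2(\R^4)$ with
this last property is called \emph{elliptic}.

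\begin{lemma}\label{lem:descent}
	There is a smooth $\R^4$-valued one-form $\theta$ on $\Sigma$ such
	that, at each $P\in\Sigma$, both $\theta$ and $d\theta$ take values
	in $P^\perp$. For all $T,T'\in T_P\Sigma$ and every unit vector
	$x\in P$,
	\begin{gather}
		\langle Tx,\theta(T')\rangle=\langle T'x,\theta(T)\rangle,
		\label{eq:symmetry}\\
		|\theta(T)\wedge\theta(T')|=\rho^-(x)\,|Tx\wedge T'x|,
		\label{eq:area}\\
		|d\theta(T,T')|^2\leq K_1\rho(x)\,|Tx\wedge T'x|^2.
		\label{eq:torsion}
	\end{gather}
\end{lemma}

\begin{proof}
	As in \cite{GLZ}, consider the $\R^4$-valued form
	$\omega(X)=A^-X$ on $\Sph^3$. Because $A^-$ is self-adjoint,
	$d\omega$ has no component normal to the sphere, and
	\begin{equation*}
		\langle d\omega(X,Y),W\rangle=C^-(X,Y,W).
	\end{equation*}
	By Lemma~\ref{lem:odd}, the contractions of $\omega$ and $d\omega$
	with $Z$ vanish. The fibers are connected, so
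	$\omega=\mathcal P^*\theta$ on $\Omega_0$ for a form $\theta$ on
	$\Sigma$. For every unit $x\in P$,
	\begin{equation*}
		\theta(T)=A^-(x)\,Tx,\qquad
		d\theta(T,T')=d\omega_x(Tx,T'x).
	\end{equation*}
	Both vectors are orthogonal to $x$. Since $x$ is arbitrary, they
	lie in $P^\perp$. The three formulas follow from the symmetry of
	$A^-$ and Lemma~\ref{lem:odd}.
\end{proof}

\subsection{The surface as the graph of a contraction}

We use an affine version of the description of great circle fibrations
in \cite{GW}. Fix $P_\infty\in\Sigma$, and identify each summand of
$\R^4=P_\infty^\perp\oplus P_\infty$ isometrically with $\C$. A plane
transverse to $P_\infty$ is the graph of a real-linear map
\begin{equation}\label{eq:graph}
	Lx=\zeta x+f\bar x,\qquad\det L=|\zeta|^2-|f|^2.
\end{equation}
We write $\D_r$ for the open disc of radius $r$ about $0\in\C$.

\begin{lemma}\label{lem:contraction}
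	After a reflection of the second summand if necessary, $\zeta$ is a
	diffeomorphism from $\Sigma\setminus\{P_\infty\}$ onto a domain
	$U\subset\C$ with compact complement. The function $f=f(\zeta)$ is
	$1$-Lipschitz on $U$, and
	\begin{equation*}
		\|df\|=|f_\zeta|+|f_{\bar\zeta}|<1.
	\end{equation*}
	Moreover, $\zeta\to\infty$ if and only if $P\to P_\infty$.
\end{lemma}

\begin{proof}
	Distinct planes of $\Sigma\setminus\{P_\infty\}$ satisfy
	$\det(L-L')\neq0$. The space of pairs of distinct points of a
	connected surface is connected. So this determinant has a fixed
	sign, which we make positive by a reflection. Then
	$|f-f'|<|\zeta-\zeta'|$.

	A nonzero tangent vector $\dot L$ is invertible, by ellipticity,
	and is a limit of difference quotients. Hence $\det\dot L>0$, that
	is, $|\dot f|<|\dot\zeta|$. Thus $\zeta$ is an injective local
	diffeomorphism and $\|df\|<1$.

	By the Lipschitz bound, $\zeta$ is bounded on a set of planes if
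	and only if $L$ is. If $L_j$ is bounded, the limits of the planes
	$P_j$ are graphs, and so differ from $P_\infty$. If
	$\|L_j\|\to\infty$, then $P_j$ contains a unit vector whose distance
	to the circle $P_\infty\cap\Sph^3$ tends to zero. Continuity of
	$\mathcal P$ gives $P_j\to P_\infty$. Therefore $\zeta$ extends to a
	continuous injection $\Sigma\to\C\cup\{\infty\}$. Its image is open
	by invariance of domain, so $\C\setminus U$ is compact.
\end{proof}

Gluing $\Sigma$ and $\C$ along $U$ gives a smooth two-sphere
$\widehat\Sigma=\C\cup\{P_\infty\}$, which contains $\Sigma$ as an open
subset. We orient it by the orientation of $\C$.

Over the chart, we identify $P$ with $\C$ by the first coordinate,
$P^\perp$ with $\C$ by the second coordinate, and $V_P$ with $\C$ by
$(x,y)\mapsto y-Lx$. The pairing of $V_P$ with $P^\perp$ becomes the
Euclidean inner product on $\C$. These identifications distort lengths
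by bounded factors when $\zeta$ is bounded. With $a=f_\zeta$ and
$b=f_{\bar\zeta}$,
\begin{equation*}
	e_x=x\,d\zeta+\bar x\,df
	=(x+a\bar x)\,d\zeta+b\bar x\,d\bar\zeta.
\end{equation*}
Two quadratic forms on $\C$ will be important:
\begin{equation}\label{eq:forms}
	\begin{aligned}
	Q(x)&=\det e_x=|x+a\bar x|^2-|b|^2|x|^2,\\
	Q^*(\psi)&=|\psi-b\bar\psi|^2-|a|^2|\psi|^2.
	\end{aligned}
\end{equation}
Both are positive definite, since $|a|+|b|<1$. The least eigenvalue of
$Q$ is
\begin{equation*}
	q=(1-|a|)^2-|b|^2\in(0,1].
\end{equation*}
In the chart, $\theta$ is a $\C$-valued one-form, and $\det\theta$ is
its determinant as a real-linear map. Fix $R$ with
$\C\setminus U\subset\D_R$, and put
\begin{equation*}
	\ell(\zeta)=\min\{1,\operatorname{dist}(\zeta,\C\setminus U)\},
\end{equation*}
with $\ell=1$ if $U=\C$.

\begin{lemma}\label{lem:chart}
	We have $\det\theta<0$ on $U$. There is a constant $c_1$ such that,
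	on $U\cap\D_{2R}$ and for all $\psi\in\C$,
	\begin{equation}\label{eq:chart-bounds}
		|d\theta|^2\leq c_1\,q\,|\det\theta|,\qquad
		|\langle\psi,\theta\rangle|^2\leq c_1\,\ell^2\,Q^*(\psi).
	\end{equation}
\end{lemma}

\begin{proof}
	At a given point of $U\cap\D_{2R}$, choose $x_0\in\C$ with $|x_0|=1$
	and $Q(x_0)=q$. Let $x\in P$ be the unit vector in the direction of
	$(x_0,Lx_0)$. Formulas \eqref{eq:area} and \eqref{eq:torsion},
	together with Lemma~\ref{lem:odd}, give
	\begin{equation}\label{eq:comparable}
		c^{-1}\rho(x)q\leq|\det\theta|\leq c\,\rho(x)q,\qquad
		|d\theta|^2\leq c\,\rho(x)q^2,
	\end{equation}
	with a uniform constant $c$. This proves the first inequality.

	Next we claim that $\rho(x)\leq c\,\ell^2$. This is clear if
	$\ell=1$. Otherwise, let $\zeta_*\in\partial U$ be a nearest boundary
	point. The function $f$ extends continuously to $\zeta_*$ and defines
	a plane $P_*$. The circle $P_*\cap\Sph^3$ lies in
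	$\overline{\Omega_0}$. If it met $\Omega$, it would meet $\Omega_0$,
	and continuity of $\mathcal P$ would give $P_*\in\Sigma$ and
	$\zeta_*\in U$. Hence $\rho=0$ on this circle, which passes within
	distance $c\,\ell$ of $x$. Since $\rho$ is smooth and nonnegative,
	the claim follows from Taylor's formula.

	It remains to do some linear algebra at a point of $U$. Rotating
	the two summands of $\R^4$, we may assume that $a,b\geq0$ there. Put
	$\mu=a+b$ and $\tau=b-a$, so that $|\tau|\leq\mu<1$. In real
	coordinates,
	\begin{align*}
		e_x(\partial_1)&=\bigl((1+\mu)x_1,\,(1-\mu)x_2\bigr),\\
		e_x(\partial_2)&=\bigl(-(1+\tau)x_2,\,(1-\tau)x_1\bigr).
	\end{align*}
	Thus \eqref{eq:symmetry} says that, for some real $u,v$,
	\begin{equation*}
		\theta(\partial_1)=\bigl((1-\mu)v,\,(1+\mu)u\bigr),\qquad
		\theta(\partial_2)=\bigl((1-\tau)u,\,-(1+\tau)v\bigr).
	\end{equation*}
	We also have
	\begin{align*}
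		-\det\theta&=(1+\mu)(1-\tau)u^2+(1-\mu)(1+\tau)v^2,\\
		Q^*(\psi)&=(1-\mu)(1-\tau)\psi_1^2+(1+\mu)(1+\tau)\psi_2^2.
	\end{align*}
	Since $\theta$ is invertible by \eqref{eq:area}, $\det\theta<0$. The
	Cauchy--Schwarz inequality gives
	\begin{equation*}
		\langle\psi,\theta(\partial_1)\rangle^2
		\leq\frac{|\det\theta|}{1-\tau^2}\,Q^*(\psi),\qquad
		\langle\psi,\theta(\partial_2)\rangle^2
		\leq\frac{|\det\theta|}{1-\mu^2}\,Q^*(\psi).
	\end{equation*}
	Both denominators are at least $q=(1-\mu)(1+\tau)$. Hence
	\begin{equation*}
		|\langle\psi,\theta\rangle|^2\leq2q^{-1}|\det\theta|\,Q^*(\psi).
	\end{equation*}
	The second inequality in \eqref{eq:chart-bounds} now follows from
	\eqref{eq:comparable} and the claim.
\end{proof}

\section{A uniform Cauchy--Riemann estimate}\label{sec:estimate}

This section concerns arbitrary elliptic surfaces and does not involve
the tensor $h$.

\subsection{The operator}

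An oriented elliptic surface $X$ carries natural complex structures;
compare \cite{McK}. If $x,x'$ is a basis of $P\in X$, then
$e_{x'}e_x^{-1}$ has no real eigenvalue. It therefore generates an
algebra $\R\oplus\R J$, with $J^2=-1$, which is independent of the
basis. Put $j=e_x^{-1}Je_x$, and fix the sign of $J$ by requiring $j$
to be positively oriented. Then $(X,j)$ is a Riemann surface and
$(V,J)$ is a complex line bundle. The complex-linear maps
$T_PX\to V_P$ are exactly the maps $e_x$, $x\in P$.

Let $\psi$ be a section of $V$, and let $\widetilde\psi$ be a local
lift to $\R^4$. Changing the lift by a section $x$ of the tautological
bundle changes $d\widetilde\psi\bmod P$ by $e_x$. Hence
\begin{equation*}
	\dbar\psi=\text{the antilinear part of }d\widetilde\psi\bmod P
\end{equation*}
is well defined. It obeys the Leibniz rule for real functions, so it is
a real-linear Cauchy--Riemann operator on $V$.

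Now suppose that $X$ is given by \eqref{eq:graph}, for a smooth
function $f(\zeta)$ with $\|df\|<1$. Then $\psi$ is a $\C$-valued
function, and $\dbar\psi$ is the $(j,J)$-antilinear part of $d\psi$.
Since $\det e_x>0$, both $j$ and $J$ are positively oriented. If
$\xi=\xi'+\xi''$ is the splitting of a real-linear map into its linear
and antilinear parts, then
\begin{equation}\label{eq:det-split}
	\det\xi=\det\xi'+\det\xi'',\qquad\det\xi'\geq0.
\end{equation}
The formula $\|\xi''\|^2=-\det\xi''$ defines a Euclidean norm on the
antilinear maps, and we always use this norm for them.

\subsection{Concave weights}

Integrals over subsets of $\C$ are taken with respect to Lebesgue
measure. The important features of the next estimate are that its
constant does not depend on $f$, and that it is small when $E$ is
small.

\begin{proposition}\label{prop:estimate}
	Let $f$ be smooth on $\D_r$, with $\|df\|<1$. For every
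	$\psi\in C_c^\infty(\D_r,\C)$ and every measurable set
	$E\subset\D_r$,
	\begin{equation}\label{eq:estimate}
		\int_E\bigl(q|\psi|^2+Q^*(\psi)\bigr)
		\leq32\,r\,|E|^{1/2}\int_{\D_r}\|\dbar\psi\|^2.
	\end{equation}
\end{proposition}

\begin{proof}
	\emph{Step 1: a weighted inequality.}
	Let $\phi>0$ be smooth, and put $x=-\phi_\zeta\psi/\phi$. By
	\eqref{eq:det-split},
	\begin{equation*}
		\det(d\psi-e_x)\geq-\|\dbar\psi\|^2.
	\end{equation*}
	The left side equals
	$|\psi_\zeta-x-a\bar x|^2-|\psi_{\bar\zeta}-b\bar x|^2$. Expanding it,
	we get
	\begin{align*}
		\phi\det(d\psi-e_x)={}&
		\phi\bigl(|\psi_\zeta|^2-|\psi_{\bar\zeta}|^2\bigr)
		+2\re\bigl(\phi_\zeta\psi\,\overline{\psi_\zeta}\bigr)\\
		&+\re\Bigl(\phi_{\bar\zeta}\bigl(a\,(\bar\psi^2)_{\bar\zeta}
		-b\,(\bar\psi^2)_\zeta\bigr)\Bigr)
		+\phi^{-1}Q(\phi_\zeta\psi).
	\end{align*}
	Integration by parts turns the integral of the first term into
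	\begin{equation*}
		\re\int\bigl(\phi_{\bar\zeta}\psi\,\overline{\psi_{\bar\zeta}}
		-\phi_\zeta\psi\,\overline{\psi_\zeta}\bigr).
	\end{equation*}
	So the first two terms together contribute
	\begin{equation*}
		\re\int\phi_\zeta\,(|\psi|^2)_{\bar\zeta}
		=-\int\phi_{\zeta\bar\zeta}|\psi|^2.
	\end{equation*}
	When the third term is integrated by parts, the derivatives of $a$
	and $b$ cancel, because $a_{\bar\zeta}=b_\zeta$. It contributes
	$\re\int(b\phi_{\zeta\bar\zeta}-a\phi_{\bar\zeta\bar\zeta})\bar\psi^2$.
	Consequently,
	\begin{equation}\label{eq:weighted}
		\begin{aligned}
		\int\phi\|\dbar\psi\|^2\geq\int\Bigl[&
		\phi_{\zeta\bar\zeta}\bigl(|\psi|^2-\re(b\bar\psi^2)\bigr)\\
		&+\re\bigl(a\phi_{\bar\zeta\bar\zeta}\bar\psi^2\bigr)
		-\phi^{-1}Q(\phi_\zeta\psi)\Bigr].
		\end{aligned}
	\end{equation}

	\medskip\noindent
	\emph{Step 2: reciprocals of concave functions.}
	Put $\Lambda=1+|a|^2-|b|^2$, so that $q=\Lambda-2|a|$. From
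	\eqref{eq:forms},
	\begin{align*}
		Q(x)&=\Lambda|x|^2+2\re(a\bar x^2),\\
		|\psi|^2-\re(b\bar\psi^2)&=\tfrac12Q^*(\psi)+\tfrac12\Lambda|\psi|^2.
	\end{align*}
	Take $\phi=1/v$, where $v$ is smooth and concave and
	$1\leq v\leq2$. Then
	\begin{equation*}
		\phi_{\zeta\bar\zeta}=-\frac{v_{\zeta\bar\zeta}}{v^2}
		+\frac{2|v_\zeta|^2}{v^3},\qquad
		\phi_{\bar\zeta\bar\zeta}=-\frac{v_{\bar\zeta\bar\zeta}}{v^2}
		+\frac{2v_{\bar\zeta}^2}{v^3}.
	\end{equation*}
	Substituting, we find that the integrand on the right of
	\eqref{eq:weighted} is
	\begin{equation*}
		\tfrac12\phi_{\zeta\bar\zeta}\,Q^*(\psi)
		-\frac1{v^2}\Bigl(\tfrac12\Lambda v_{\zeta\bar\zeta}|\psi|^2
		+\re\bigl(av_{\bar\zeta\bar\zeta}\bar\psi^2\bigr)\Bigr).
	\end{equation*}
	Concavity means that
	$|v_{\bar\zeta\bar\zeta}|\leq-v_{\zeta\bar\zeta}=-\Delta v/4$. The
	integrand is therefore at least
	$\frac{-\Delta v}{8v^2}\bigl(Q^*(\psi)+q|\psi|^2\bigr)$. We conclude
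	that
	\begin{equation}\label{eq:concave}
		\int(-\Delta v)\bigl(q|\psi|^2+Q^*(\psi)\bigr)
		\leq32\int\|\dbar\psi\|^2.
	\end{equation}

	\medskip\noindent
	\emph{Step 3: choice of the weight.}
	By inner regularity, we may assume that $E$ is compact. Given
	$\varepsilon>|E|$, choose a smooth function $F>0$ on
	$\overline{\D_r}$ with $F\geq1$ on $E$ and $\int F\leq\varepsilon$.
	By \cite{CNS}, the Dirichlet problem
	\begin{equation*}
		\det\nabla^2u=F\ \text{ in }\D_r,\qquad
		u=0\ \text{ on }\partial\D_r,
	\end{equation*}
	has a smooth convex solution. Let $u_0=\max|u|>0$. The image of
	$\nabla u$ contains the disc of radius $u_0/(2r)$; this is
	Alexandrov's estimate. Comparing areas gives
	$\pi u_0^2\leq4r^2\varepsilon$. On $E$ we have
	$\Delta u\geq2\sqrt F\geq2$.

	The function $v=1-u/u_0$ is concave, takes values in $[1,2]$, and
	satisfies
	\begin{equation*}
		-\Delta v\geq\frac2{u_0}\geq\frac1{r\sqrt\varepsilon}
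		\qquad\text{on }E.
	\end{equation*}
	Insert it into \eqref{eq:concave} and let $\varepsilon\downarrow|E|$.
\end{proof}

\section{Vanishing on the three-sphere and rigidity}\label{sec:vanishing}

We return to the surface $\Sigma$ and the form $\theta$ of
Section~\ref{sec:circles}, and derive a contradiction.

We use two standard facts about smooth real-linear Cauchy--Riemann
operators on complex line bundles
\cite[Section~2.3 and Theorem~C.1.10]{MS}. By Carleman's similarity
principle, a nontrivial solution on a connected surface has isolated
zeros, each of positive index. By the Riemann--Roch theorem, on a bundle
of degree $d$ over the sphere the solutions form a real vector space of
dimension at least $2d+2$.

\subsection{The equation for the multipliers}

For a section $\psi$ of $V$, the pairing $\langle\psi,\theta\rangle$ is
a real one-form on $\Sigma$. For $\xi\in\Hom(T\Sigma,V)$, write
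\begin{equation*}
	\langle\xi\wedge\theta\rangle(T,T')
	=\langle\xi T,\theta(T')\rangle-\langle\xi T',\theta(T)\rangle.
\end{equation*}
By \eqref{eq:symmetry}, this vanishes when $\xi$ is complex-linear.
Since $d\theta$ takes values in $P^\perp$, differentiating a lift of
$\psi$ gives
\begin{equation}\label{eq:leibniz}
	d\langle\psi,\theta\rangle
	=\langle\dbar\psi\wedge\theta\rangle+\langle\psi,d\theta\rangle.
\end{equation}

\begin{lemma}\label{lem:multiplier}
	There is a smooth real-linear bundle map $\mathcal W$ over $\Sigma$,
	from $V$ to the antilinear maps $T\Sigma\to V$, such that
	$\langle\psi,\theta\rangle$ is closed whenever
	\begin{equation}\label{eq:multiplier}
		\dbar\psi=\mathcal W\psi.
	\end{equation}
	On $U\cap\D_{2R}$ it satisfies
	$\|\mathcal W\psi\|^2\leq\frac14c_1q|\psi|^2$.
\end{lemma}

\begin{proof}
	Choose an area form $\wedge$ on $V$, and define
	$\vartheta\in\Hom(T\Sigma,V)$ by
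	$w\wedge\vartheta(T)=\langle w,\theta(T)\rangle$ for $w\in V$. Then
	$\langle\xi\wedge\theta\rangle$ is twice the polarization of the
	determinant, evaluated on $\xi$ and $\vartheta$. For this bilinear
	form, the orthogonal complement of the complex-linear maps consists
	of the antilinear maps. So $\vartheta$ is antilinear. It is
	invertible by \eqref{eq:area}, and we may set
	\begin{equation*}
		\mathcal W\psi
		=-\frac{\langle\psi,d\theta\rangle}
		{\langle\vartheta\wedge\theta\rangle}\,\vartheta.
	\end{equation*}
	This is independent of the area form. Closedness follows from
	\eqref{eq:leibniz}. In the chart we can take $\vartheta=i\theta$,
	which gives
	\begin{equation*}
		\|\mathcal W\psi\|^2
		=\frac{|\langle\psi,d\theta\rangle|^2}{4|\det\theta|}.
	\end{equation*}
	Now apply Lemma~\ref{lem:chart}.
\end{proof}

\subsection{Approximation by closed elliptic surfaces}

To solve \eqref{eq:multiplier}, we fill in the complement of $\Sigma$
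in $\widehat\Sigma$ while leaving a large compact part of $\Sigma$
unchanged.

\begin{lemma}\label{lem:filling}
	Let $G\subset\Sigma$ be a compact set containing
	$\widehat\Sigma\setminus\D_R$. There is a smooth function
	$f_G:\C\to\C$ with $\|df_G\|<1$ that agrees with $f$ near $G\cap\C$.
	Through \eqref{eq:graph}, it makes $\widehat\Sigma$ an elliptic
	surface that coincides with $\Sigma$ near $G$. The bundle $V$ of this
	surface has degree one.
\end{lemma}

\begin{proof}
	By Kirszbraun's theorem \cite{K}, $f$ extends to a $1$-Lipschitz map
	$\C\to\C$. Let $f^\varepsilon$ be its mollification at scale
	$\varepsilon$, multiplied by $1-\varepsilon$. Then
	$\|df^\varepsilon\|\leq1-\varepsilon$, and $f^\varepsilon\to f$ in
	$C^1$ on compact subsets of $U$. Choose
	$\kappa\in C_c^\infty(\C\setminus G)$ equal to one near
	$\C\setminus U$, and put
	\begin{equation*}
		f_G=(1-\kappa)f+\kappa f^\varepsilon.
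	\end{equation*}
	The set $\supp\kappa\cap\supp(1-\kappa)$ is a compact subset of $U$,
	so $\|df_G\|<1$ there for small $\varepsilon$. Elsewhere $f_G$ agrees
	locally with $f$ or with $f^\varepsilon$. The new surface is elliptic
	over $\C$, since $\det e_x=Q(x)>0$ for $x\neq0$.

	A nonzero vector $w\in P_\infty$ defines a section $w\bmod P$ of $V$.
	It has no zero over $\C$, where the planes are transverse to
	$P_\infty$. At $P_\infty$ it vanishes, and its derivative is the
	complex-linear isomorphism $-e_w$. So the degree is one.
\end{proof}

\begin{proposition}\label{prop:solutions}
	Equation \eqref{eq:multiplier} has two smooth solutions
	$\psi^1,\psi^2$ on $\Sigma$ that are linearly independent over $\R$
	at every point of $U$ and satisfy
	\begin{equation}\label{eq:integrable}
		\int_{U\cap\D_R}Q^*(\psi^i)<\infty,\qquad i=1,2.
	\end{equation}
\end{proposition}

\begin{proof}
	\emph{Step 1: the approximate equations.}
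	Choose a compact set $G\subset\Sigma$, containing
	$\widehat\Sigma\setminus\D_R$, so large that
	$E=(U\cap\D_R)\setminus G$ satisfies
	\begin{equation}\label{eq:small}
		64\,c_1R\,|E|^{1/2}\leq\tfrac12.
	\end{equation}
	Fix an area form on $\Sigma$, and use it with the metric of
	$V\cong P^\perp$ to define $L^2(G)$. Choose
	$\chi_k\in C_c^\infty(\Sigma)$ with $0\leq\chi_k\leq1$ and
	$\chi_k=1$ on $G$, such that every compact subset of $\Sigma$ lies in
	$\{\chi_k=1\}$ for large $k$.

	Apply Lemma~\ref{lem:filling} to $\supp\chi_k$. Denote the objects
	attached to the resulting closed surface by $V_k$, $\dbar_k$, $q_k$,
	and $Q_k^*$. They agree with those of $\Sigma$ near $\supp\chi_k$.
	Hence
	\begin{equation}\label{eq:approximate}
		\dbar_k\psi=\chi_k\mathcal W\psi
	\end{equation}
	is a smooth real-linear Cauchy--Riemann equation on a bundle of
	degree one over $\widehat\Sigma$.

	Its solution space has dimension at least four. We can therefore
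	choose a two-dimensional space $H_k$ of solutions vanishing at
	$P_\infty$. The indices of the zeros of a nonzero solution are
	positive and add up to one. Thus a nonzero element of $H_k$ has no
	zero in $\C$.

	\medskip\noindent
	\emph{Step 2: a uniform bound.}
	Fix $\eta\in C_c^\infty(\D_{2R})$ with $0\leq\eta\leq1$ and
	$\eta=1$ on $\D_R$. The support of $d\eta$ is contained in $G$, where
	the complex structures do not depend on $k$. For a solution $\psi$ of
	\eqref{eq:approximate}, Lemma~\ref{lem:multiplier} gives
	\begin{equation*}
		\|\dbar_k(\eta\psi)\|^2
		\leq c_1\mathbf 1_E\,q_k|\eta\psi|^2+c\,\mathbf 1_G|\psi|^2
		\qquad\text{on }\D_{2R}.
	\end{equation*}
	Here and below, $c$ is independent of $k$ and $\psi$. We integrate
	and apply Proposition~\ref{prop:estimate} with $r=2R$. By
	\eqref{eq:small},
	\begin{equation*}
		\int\|\dbar_k(\eta\psi)\|^2
		\leq\frac12\int\|\dbar_k(\eta\psi)\|^2+c\|\psi\|^2_{L^2(G)}.
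	\end{equation*}
	Absorb the first term on the right. A second application of the
	proposition, now to the set $\D_R$, yields
	\begin{equation}\label{eq:uniform}
		\int_{\D_R}Q_k^*(\psi)\leq c\|\psi\|^2_{L^2(G)}.
	\end{equation}

	\medskip\noindent
	\emph{Step 3: passage to the limit.}
	Let $\psi_k^1,\psi_k^2$ be a basis of $H_k$ that is orthonormal in
	$L^2(G)$. On each compact subset of $\Sigma$, equation
	\eqref{eq:approximate} coincides with \eqref{eq:multiplier} for
	large $k$. On each compact subset of $U$, the form $Q_k^*$ is
	eventually equal to $Q^*$, which is uniformly positive definite there.
	Thus \eqref{eq:uniform} bounds $\psi_k^i$ in
	$L^2_{\mathrm{loc}}(\Sigma)$.

	By interior elliptic estimates, a subsequence converges in
	$C^\infty_{\mathrm{loc}}(\Sigma)$ to solutions $\psi^1,\psi^2$ of
	\eqref{eq:multiplier}. They are orthonormal in $L^2(G)$, since $G$ is
	compact. Fatou's lemma and \eqref{eq:uniform} give
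	\eqref{eq:integrable}.

	A nontrivial real linear combination of $\psi^1,\psi^2$ is therefore
	a nontrivial solution on the connected surface $\Sigma$. A zero of it
	in $U$ would be isolated and of positive index. The same combination
	of $\psi_k^1,\psi_k^2$ would then have a zero nearby for large $k$,
	contrary to Step~1. This proves the pointwise independence.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
	Suppose that $h\not\equiv0$. Proposition~\ref{prop:nullity} gives
	$m=3$. With $\psi^1,\psi^2$ as in Proposition~\ref{prop:solutions},
	consider the smooth closed one-forms
	\begin{equation*}
		\lambda_i=\langle\psi^i,\theta\rangle\qquad\text{on }\Sigma.
	\end{equation*}
	By \eqref{eq:chart-bounds} and \eqref{eq:integrable},
	\begin{equation}\label{eq:decay}
		\int_{U\cap\D_R}\ell^{-2}|\lambda_i|^2<\infty.
	\end{equation}
	Extend $\lambda_i$ by zero to $\widehat\Sigma$. The extension is in
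	$L^2$, and we claim that it is weakly closed.

	For small $\varepsilon>0$, let
	$\kappa_\varepsilon=\min\{1,(\ell/\varepsilon-1)_+\}$, with value one
	at $P_\infty$. This is a Lipschitz function with compact support in
	$\Sigma$. We have $\kappa_\varepsilon\lambda_i\to\lambda_i$ in $L^2$.
	Moreover, \eqref{eq:decay} gives
	\begin{equation*}
		\int|d(\kappa_\varepsilon\lambda_i)|^2
		\leq4\int_{\{\varepsilon\leq\ell\leq2\varepsilon\}}
		\ell^{-2}|\lambda_i|^2\longrightarrow0.
	\end{equation*}
	This proves the claim.

	Since $\widehat\Sigma$ is a sphere, $\lambda_i=du_i$ for some
	$u_i\in W^{1,2}(\widehat\Sigma)$. Smooth approximation and Stokes'
	theorem give
	\begin{equation*}
		0=\int_{\widehat\Sigma}du_1\wedge du_2
		=\int_U\det(\psi^1,\psi^2)\,\det\theta.
	\end{equation*}
	The last integrand is continuous and nowhere zero on the nonempty
	connected set $U$. This is a contradiction.
\end{proof}

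\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
	Replace a component of $N$ by its universal cover $\Sph^{n-1}$,
	which has a global unit normal. By Lemma~\ref{lem:gauss-codazzi}, its
	second fundamental form is an almost Codazzi saddle tensor. It
	vanishes by Theorem~\ref{thm:tensor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Lemma~\ref{lem:gauss-codazzi} and Theorem~\ref{thm:tensor}, applied
	to $\partial M$, give $h=0$. This uses the sectional curvature bound
	only at boundary points. The boundary is now convex and isometric to
	$\Sph^{n-1}$, and $\Ric_g\geq(n-1)g$. Hence $M\cong\Sph^n_+$ by
	\cite[Theorem~2]{HW}. The same proof gives Remark~\ref{rem:ricci}.
\end{proof}

\begin{remark}
	For $n\geq5$, Lemma~\ref{lem:gauss-codazzi} and
	Proposition~\ref{prop:nullity} give $h=0$ as soon as
	$\sec_{\partial M}\leq1\leq\sec_g$. For $n=4$, the domains bounded by
	Cartan's hypersurface show that this fails. That hypersurface is not
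	simply connected. Our proof in dimension four uses that the boundary
	is round, and it does not decide whether a simply connected boundary
	with $\sec_{\partial M}\leq1$ must be totally geodesic.
\end{remark}

\end{document}
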